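\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\bS{\mathbb{S}}
\def\M{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cE{\mathcal{E}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fq{\mathfrak{q}}
\def\ft{\mathfrak{t}}
\def\TMF{\mathit{TMF}}
\def\tmf{\mathit{tmf}}
\def\lra{\longrightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\phi{\varphi}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
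\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Cooperations for periodic topological modular forms]
{On the cooperation algebra of periodic topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{topological modular forms, cooperations, isogenies, Galois descent}
\subjclass[2020]{Primary 55N34, 55P43; Secondary 55S25, 55T15}

\begin{abstract}
We determine $\TMF_*\TMF$ at every prime, including $2$ and $3$, by splitting
$\TMF\wedge\TMF$ as a module spectrum. Localized at $2$, and without any
completion, it is a wedge of countably many copies of each of $\TMF$,
$\TMF_0(5)$ and $\Sigma^{16i}\TMF_0(3)$ for $i=0,1,2$. The same holds for
$\TMF\wedge\tmf$. Isogenies and Galois descent take the place of Brown--Gitler
spectra. We deduce that every stable operation on $\TMF$ is a limit of Hecke
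operations and that the $\TMF$-based Adams spectral sequence has an algebraic
$\mathrm{E}_2$-term.
\end{abstract}
\maketitle

\section*{Introduction}

We compute the cooperations of the periodic spectrum $\TMF$ of topological
modular forms, localized at an arbitrary prime~$p$. Let
\[
P_p=
\begin{cases}
\TMF\vee\TMF_0(5)\vee\TMF_0(3)\vee\Sigma^{16}\TMF_0(3)\vee\Sigma^{32}\TMF_0(3)
   &\text{if $p=2$},\\
\TMF\vee\Sigma^{36}\TMF\vee\TMF_0(2)\vee\Sigma^{4}\TMF_0(2)&\text{if $p=3$},\\
\bigvee_{0\leq i\leq5}\Sigma^{4i}\TMF&\text{if $p\geq5$}.
\end{cases}
\]
Our main result, Theorem~\ref{thm:main}, gives equivalences of left
$\TMF$-modules
\[
\TMF\wedge\TMF\;\simeq\;\bigvee_{\mathbb{N}}P_p\;\simeq\;\TMF\wedge\tmf,
\]
and the same for all higher smash powers. The homotopy groups of the summands
are known \cite{BrunerRognes,MR,BO}, so this determines $\TMF_*\TMF$ as a
$\TMF_*$-module, torsion included. It also determines $\tmf_*\tmf$ once
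$\Delta^{24}$ is inverted on one side. It does not describe the
$\Delta^{24}$-power torsion in $\tmf_*\tmf$.

At height one, the periodic cooperations were found by Adams, Harris and
Switzer~\cite{AHS}, and Adams and Clarke~\cite{AC} proved that $KU_*KU$ is
free. For the connective Adams summand $\ell$, Kane~\cite{Kane} and
Lellmann~\cite{Lellmann} used Brown--Gitler spectra, while Baker and
Richter~\cite{BR} reached $\ell_*\ell$ and its products by base change from
complex cobordism. At height two, Culver~\cite{Culver} and Tatum~\cite{Tatum}
treated $BP\langle2\rangle$. Clarke and Johnson~\cite{CJ}, Baker~\cite{Baker}
and Laures~\cite{Laures} described the cooperations of Landweber exact elliptic
theories by modular forms in two variables, and Baker viewed these as functions
on isogenies. The difficulty for $\TMF$ lies at the primes $2$ and $3$, where
it is not complex orientable.

The work closest to ours is that of Behrens, Ormsby, Stapleton and
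Stojanoska~\cite{BOSS} at the prime~$2$. Davis, Mahowald and Rezk~\cite{MR,DM}
had built a connective model of $\TMF_0(3)$ from the first Brown--Gitler pieces
of $\tmf\wedge\tmf$, and in~\cite{BOSS} the next few pieces are assembled into
a model of $\TMF_0(5)$. That paper also describes the $K(2)$-localization of
$\TMF\wedge\TMF$ as a homotopy fixed point spectrum and embeds $\TMF_*\TMF$ in
a product of rings $\pi_*\TMF_0(N)$, but it does not compute these groups.
Behrens, Bhattacharya and Culver~\cite{BBC} later decomposed the $v_2$-local
Brown--Gitler comodules which approximate $\tmf\wedge\tmf$ algebraically. Our
result shows that the levels $3$ and $5$ seen in low degrees account, together
with $\TMF$ itself, for the whole periodic object. Splittings of finite
$\TMF$-modules with level structure were studied by Meier~\cite{Meier}.

Like~\cite{BR}, we start from complex cobordism and make no use of the
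Brown--Gitler filtration. We calculate over a Galois extension of $\TMF$ where
formal groups give the answer, and then descend. Apart from the sign $\pm1$,
the descent is wild only at the supersingular point. There the cooperations
have a basis of idempotents which the Galois group permutes, and an idempotent
cannot support a differential.

Section~\ref{sec:recoll} introduces the Galois extension. In
Section~\ref{sec:isog} we use the density of isogenies to show that the
elliptic homology of $\TMF$ is projective, and Section~\ref{sec:sign} deals
with the descent along $\pm1$. The basis of idempotents is constructed in
Section~\ref{sec:perm} and realized by maps of spectra in
Section~\ref{sec:idem}. This gives the splitting up to induced summands, which
we remove in Section~\ref{sec:additive} by a theorem of Bass.

In Section~\ref{sec:detect} we show that every finite piece of
$\TMF\wedge\TMF$ is split off by finitely many isogenies. The consequences for
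products, operations and the Adams spectral sequence are drawn in
Section~\ref{sec:mult}, which ends with a summary.

\section{Recollections on $\TMF$ and its Galois extensions}\label{sec:recoll}

Spectra and stacks are localized at $p$. We write $\M$ for the moduli stack of
elliptic curves, $\omega$ for its Hodge bundle and $R$ for $\TMF$. Brackets
$[\ ,\ ]$ denote homotopy classes of $R$-module maps, and compact $R$-modules
are called \emph{finite}. A module over a ring spectrum is \emph{projective} if
it is a retract of a wedge of unsuspended copies of the ring. We write
$L^{(\infty)}$ for a countably infinite wedge of copies of $L$, and $\Add(L)$
for the class of retracts of $L^{(\infty)}$. The Eilenberg swindle gives
\begin{equation}\label{eqn:swindle}
L'\vee L^{(\infty)}\simeq L^{(\infty)}\qquad\text{for $L'\in\Add(L)$}.
\end{equation}

We rely on the following results.
\begin{itemize}
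\item Global sections over the derived stack $\M$ commute with colimits, and a
finite \'etale Galois cover of $\M$ yields a faithful Galois extension of $R$
\cite{MM,Rognes}. The homotopy fixed point spectral sequences attached to a
faithful Galois extension have a horizontal vanishing line at a finite page
\cite{MathewGalois}, so their infinite cycles are represented by homotopy
classes.
\item We have $R_0=\Z_{(p)}[j]$, and each $\pi_tR$ is finitely generated over
$R_0$. At $p=3$ the form $\Delta^3$ lifts to a unit in $\pi_{72}R$. See
\cite{BrunerRognes}. It follows that $[L,L']$ is a finitely generated
$R_0$-module when $L$ and $L'$ are finite.
\item At $p=2$ the map $\pi_{16r}\TMF_0(3)\to\pi_{16r}\TMF_1(3)$ is bijective
for all $r\in\Z$ \cite{MR,HM}.
\end{itemize}

Let $\zeta$ be a primitive root of unity, of order $3$ if $p=2$ and of order
$4$ if $p$ is odd. We choose a Galois cover $Y\to\M$ as follows. For $p=2$ let
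$Y=\M(3)$, which is obtained from $\M_1(3)$ by adjoining $\zeta$ and
$\Delta^{1/3}$. For odd $p$, the stack $\M(2)$ of curves
$y^2=(x-e_1)(x-e_2)(x-e_3)$ carries the square root
\[
\delta=4(e_1-e_2)(e_1-e_3)(e_2-e_3)
\]
of $\Delta$, and $Y$ is obtained from $\M(2)$ by adjoining $\zeta$ and a
section $\sqrt\delta$ of $\omega^3$. In both cases $Y$ is an affine scheme. Let
$E$ be its even periodic elliptic spectrum and $\widetilde G$ the Galois group.

The automorphism $-1$ of the universal curve gives a central element of
$\widetilde G$ which acts trivially on $E_0$. Put
\[
B=E^{h\{\pm1\}},\qquad G=\widetilde G/\{\pm1\},
\]
so that $R\to B$ is a faithful $G$-Galois extension. Let $G_0\subset G$ be the
stabilizer of $\zeta$. The pair $(G,G_0)$ is $(S_4,A_4)$ if $p=2$ and
$(S_3\times C_2,S_3)$ if $p$ is odd. For $p\leq3$ we let $C_p$ denote a
subgroup of $G_0$ of order $p$; it is unique up to conjugacy.

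\begin{lem}\label{lem:B}
The map $B_0\to E_0$ is an isomorphism, and the following hold as
$R$-modules.
\begin{enumerate}
\item[(a)] $B$ is a wedge of two copies of
$\bigvee_{0\leq i\leq2}\Sigma^{16i}\TMF_0(3)$ if $p=2$, and of two copies of
$\TMF_0(2)\vee\Sigma^4\TMF_0(2)$ if $p$ is odd. For $p\geq5$ we have
$B^{(\infty)}\simeq P_p^{(\infty)}$.
\item[(b)] If $H\subset G$ is not contained in $G_0$, then
$B^{h(H\cap G_0)}\simeq B^{hH}\vee B^{hH}$.
\item[(c)] If $p=3$, then $B^{hC_3}$ is a wedge of two copies of
$R\vee\Sigma^{36}R$.
\end{enumerate}
\end{lem}
\begin{proof}
By the Leibniz rule, a unit on the zero line of a homotopy fixed point spectral
sequence is an infinite cycle as soon as some power of it with exponent prime
to $p$ is one.

Let $p=2$. The classes $\zeta^a\Delta^{2b/3}$ with $0\leq a\leq1$ and
$0\leq b\leq2$ form a basis of $E_*$ over $\pi_*\TMF_1(3)$. They have degree
$16b$ and their cubes come from $\TMF_0(3)$, so they lift to $B_*$. The lifts
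split $E$ equivariantly for $\{\pm1\}$ into suspensions of $\TMF_1(3)$. Taking
fixed points gives (a) and $B_0\cong E_0$. For odd $p$ we have
$B_*=\pi_*\TMF(2)[\zeta]$, and $\pi_*\TMF(2)$ is free over $\pi_*\TMF_0(2)$ on
$1$ and the unit $e_2-e_3$. If $p\geq5$, then $\pi_*\TMF_0(2)$ is free over
$R_*$ on classes of degrees $0,4,8$. Since $B$ has period $4$ and $R$ has
period $24$, we get $\Add(B)=\Add(P_p)$, and \eqref{eqn:swindle} applies.

The classes $1,\zeta$ lift to $B^{hG_0}$. They give a map $R\vee R\to B^{hG_0}$
which is an equivalence after base change to $B$, hence an equivalence. Now (b)
follows from $G/(H\cap G_0)\cong G/H\times G/G_0$. For (c) use
$1,\zeta,\delta^3,\zeta\delta^3$ in the same way, noting that
$(\delta^3)^2=\Delta^3$.
\end{proof}

By Galois descent, $B\wedge_R(-)$ identifies $R$-modules with $B$-modules
carrying a semilinear $G$-action. It takes $B^{hH}$ to $B\wedge G/H_+$. In
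particular $B^{hH}$ is finite, and it is a retract of $B^{hH'}$ if
$H'\subset H$ has index prime to~$p$. For an $R$-module $L$, the group
\[
h(L)=\pi_0(B\wedge_RL)
\]
is a module over the skew group ring $\Pi=B_0\rtimes G$, and
\begin{equation}\label{eqn:maps}
[B^{hH},L]\cong\pi_0\bigl((B\wedge_RL)^{hH}\bigr).
\end{equation}
A map detected by $a\in h(L)^H$ induces the homomorphism $B_0[G/H]\to h(L)$
which sends $gH$ to $ga$. Taking $H=1$ we get $[B,L]=h(L)$, so $h$ identifies
$\Add(B)$ with the category of countably generated projective $\Pi$-modules.

The transfer $\tr\colon B\to R$ induces $\sum_{g\in G}g$ on $\pi_0$. Let
$\ft=\tr(B_0)\subset R_0$ and $\fm=(p,j)$.

\begin{lem}\label{lem:trace}
If $p\geq5$, then $\ft=R_0$. If $p\leq3$, then $\ft$ contains an ideal
$\fa=(p^c,j^c)$ with $c\geq1$.
\end{lem}
\begin{proof}
Let $\kappa$ be an algebraically closed field over $R_0$. The group $G$
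permutes the local factors of $B_0\otimes_{R_0}\kappa$ transitively, with
stabilizer $\Aut(C')/\{\pm1\}$ for the corresponding curve $C'$. The trace of
the idempotent of one factor is the order of this stabilizer. That order is
invertible in $\kappa$ unless $C'$ is supersingular and $p\leq3$, in which case
$p=j=0$ in $\kappa$.
\end{proof}

Suppose that $p\leq3$. Then there is only one supersingular curve $C$ over
$\overline\F_p$, given by $y^2+y=x^3$ or by $y^2=x^3-x$. Its Frobenius $\pi$
over $\F_p$ satisfies $\pi^2=-p$. Hence the quaternion order $\cO=\End(C)$, the
group $\Gamma=\cO^\times$ and the group
\[
\bS=\Aut(\widehat C)=(\cO\otimes\Z_p)^\times
\]
are all defined over $k=\F_{p^2}$. The curve $C$ acquires the level structure
of $Y$ over $k$, and $\widetilde G$ has order $2|\Gamma|$. Therefore $B_0$ has
a single maximal ideal $\fn$ over $\fm$, with residue field $k$. This
identifies $\widetilde G$ with the automorphism group of the pair $(k,C)$, and
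$G_0$ with $\Gamma/\{\pm1\}$.

\section{Isogenies and the elliptic homology of $\TMF$}\label{sec:isog}

From now on $T$ stands for either $\TMF$ or $\tmf$. Accordingly $\M_T$ stands
for $\M$ or for the stack of all Weierstrass cubics. The complex bordism of $T$
is even and presents $\M_T$ as an affine stack over the stack
$\M_{\mathrm{fg}}$ of formal groups \cite{MM,MathewHomology}. As $E$ is
Landweber exact, we obtain
\[
E_*T=A\otimes_{E_0}E_*,\qquad \Spec A=Y\times_{\M_{\mathrm{fg}}}\M_T.
\]
A point of $\Spec A$ is thus a triple $(x,C',\alpha)$, where $x$ is a point of
$Y$ with curve $C_x$, and $\alpha\colon\widehat C_x\to\widehat C'$ is an
isomorphism of formal groups. The ring $A$ is countable. It is flat over $E_0$,
because $\M_T\to\M_{\mathrm{fg}}$ is flat away from the cuspidal cubic in
characteristic $p$, and that cubic does not occur as $C'$. The element
$-1\in\widetilde G$ acts trivially on $A$, since
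$(x,C',-\alpha)\cong(x,C',\alpha)$.

The fibre of $\Spec A$ over a geometric point $x\colon\Spec\kappa\to Y$ has one
of three forms.
\begin{itemize}
\item In characteristic zero it is $\Spec\kappa[c_4,c_6]$, with $\Delta$
inverted if $T=\TMF$.
\item If $C_x$ is ordinary, it is a pro-\'etale $\Z_p^\times$-torsor over the
height one locus of $(\M_T)_\kappa$. This locus is smooth, connected and of
dimension one.
\item If $C_x$ is supersingular, it is the profinite set
$\coprod_{C'}\Aut(C')\backslash\Iso(\widehat C_x,\widehat C')$, where $C'$ runs
through the supersingular curves. It is reduced because the Hasse invariant has
simple zeros \cite[12.4.3]{KM}.
\end{itemize}

An isogeny $C_x\to C'$ of degree prime to $p$ induces an isomorphism of formal
groups. We call the resulting point of the fibre an \emph{isogeny point}. Such
an isogeny is the quotient by a cyclic subgroup of some order $N$, followed by
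multiplication by some $m\geq1$ and by an isomorphism. We call $\sigma=(m,N)$
its \emph{type} and put $D_\sigma=\TMF_0(N)$.

The sheaf of elliptic spectra is functorial for isogenies of invertible degree,
compatibly with their effect on formal groups; see \cite{Behrens} and
\cite{Davies}. So each type gives a map of commutative ring spectra
$q_\sigma\colon T\to D_\sigma$, which extends to a map of $R$-algebras
\[
\Psi_\sigma\colon R\wedge T\lra D_\sigma.
\]
These are the maps considered in \cite[\S7]{BOSS}. The ring
$A_\sigma=\pi_0(E\wedge_RD_\sigma)$ is finite \'etale over $E_0$, and
$\Psi_\sigma\colon A\to A_\sigma$ is evaluation at the isogeny points of type
$\sigma$. For a finite set $S$ of types we write $D_S$, $A_S$ and $\Psi_S$ for
the products over $\sigma\in S$.

\begin{prop}\label{prop:dense}
For every finitely generated $E_0$-module $Q$, the map
\[
A\otimes_{E_0}Q\lra\prod_\sigma A_\sigma\otimes_{E_0}Q
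\]
is injective.
\end{prop}
\begin{proof}
Filter $Q$ by modules $E_0/\fq$ with $\fq$ prime, and embed each of these in an
algebraically closed field. As $A$ and the $A_\sigma$ are flat, it is enough to
show that a function $f$ on a geometric fibre is zero if it vanishes at all
isogeny points.

For supersingular curves we have
$\Hom(C_x,C')\otimes\Z_p=\Hom(\widehat C_x,\widehat C')$ by Tate's theorem
\cite{WM}, so the isogeny points are dense.

Suppose that $C_x$ is not supersingular. Then each $\Hom(C_x,C')$ is a lattice
of rank at most two, so it has $O(\sqrt l)$ elements of degree $l$. But $C_x$
has $l+1$ subgroups of order $l$ for each prime $l\neq p$. Hence infinitely
many curves $C'$ occur in isogeny points. The positive integers prime to $p$
are Zariski dense in $\mathbb{G}_m$ in characteristic zero and are dense in
$\Z_p^\times$. So $f(x,C',\alpha)=0$ for these $C'$ and for \emph{all}
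$\alpha$. In characteristic zero, each homogeneous component of $f$ is then a
modular form with infinitely many zeros. In characteristic $p$, the function
$f$ lives on a finite \'etale cover of the height one locus and has infinitely
many zeros on each component. In both cases $f=0$.
\end{proof}

The next argument is a direct form of the Mittag-Leffler criterion of Raynaud
and Gruson~\cite{RG}.

\begin{prop}\label{prop:proj}
Given finitely many elements of $A$, there are a finite set $S$ and an
$E_0$-linear map $\rho\colon A_S\to A$ such that $\rho\Psi_S$ fixes them.
Moreover $A$ is a projective $E_0$-module.
\end{prop}
\begin{proof}
The elements define a map $\iota\colon V\to A$ with $V$ free of finite rank.
Since $E_0$ is Noetherian, the images of the dual maps
$(\Psi_S\iota)^*\colon A_S^*\to V^*$ stabilize at some $S$. Let $Q$ be the
cokernel for this $S$. The element $\iota\in A\otimes V^*$ maps to zero in
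every $A_\sigma\otimes Q$, hence in $A\otimes Q$. It therefore comes from some
$\rho\in A\otimes A_S^*$, which means that $\iota=\rho\Psi_S\iota$.

Enumerate $A=\{a_1,a_2,\ldots\}$. Put $u_0=0$, and choose
$u_i=\rho_i\Psi_{S_i}$ fixing $a_1,\ldots,a_i$ and the image of $\rho_{i-1}$.
Then $u_iu_{i-1}=u_{i-1}$. The map
\[
a\longmapsto\bigl(\Psi_{S_i}(a-u_{i-1}a)\bigr)_{i\geq1}
\]
lands in the projective module $\bigoplus_iA_{S_i}$. Its composite with
$\sum_i\rho_i$ is $\sum_i(u_i-u_{i-1})$, which is the identity.
\end{proof}

\section{Descent along the sign}\label{sec:sign}

Call a commutative $R$-algebra $D$ \emph{admissible} if
\begin{enumerate}
\item[(i)] $B\wedge_RD$ is a projective $B$-module and $h(D)$ is countable, and
\item[(ii)] in case $p\leq3$, the ring $h(D)/\fn h(D)$ is the ring of locally
constant $k$-valued functions on a profinite set $X_D$.
\end{enumerate}
The set $X_D$ is second countable and carries an action of $G$. If $D$ and $D'$
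are admissible then so is $D\wedge_RD'$, with profinite set $X_D\times X_{D'}$.

\begin{prop}\label{prop:adm}
The algebras $B^{hH}$, $\TMF_0(N)$ for $N$ prime to $p$, $R\wedge T$ and
$R\wedge B^{hH}$ are admissible. For each of them $h(D)=\pi_0(E\wedge_RD)$.
\end{prop}
\begin{proof}
The ring $A_D=\pi_0(E\wedge_RD)$ is finite \'etale over $E_0$ in the first two
cases, equal to $A$ in the third, and finite \'etale over $E_0\TMF$ in the
fourth. So it is projective over $E_0$ by Proposition~\ref{prop:proj}. In each
case $\pi_*(E\wedge_RD)=A_D\otimes_{E_0}E_*$ and $-1$ acts trivially on $A_D$.

Let $\mathrm{E}_r(D)$ be the homotopy fixed point spectral sequence for
$\{\pm1\}$ acting on $E\wedge_RD$. It converges to $\pi_*(B\wedge_RD)$. We
claim that $A_D$ consists of infinite cycles. This holds for $D=R$ by
Lemma~\ref{lem:B}. If $A_D$ survives to the $r$-th page, then flatness gives
$\mathrm{E}_r(D)=A_D\otimes_{E_0}\mathrm{E}_r(R)$, and $d_r$ restricts to an
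$E_0$-linear derivation
\[
A_D\lra A_D\otimes_{E_0}Q,\qquad Q=\mathrm{E}_r^{r,r-1}(R).
\]
This derivation vanishes when $A_D$ is \'etale over $E_0$. As $Q$ is finitely
generated, naturality for the $\Psi_\sigma$ and Proposition~\ref{prop:dense}
show that it vanishes for $D=R\wedge T$. It then vanishes in the fourth case,
again by \'etaleness. This proves the claim.

Thus $h(D)\to A_D$ is onto. A $B_0$-linear section defines a map to
$B\wedge_RD$ from a projective $B$-module with $\pi_0=A_D$. This map becomes an
equivalence over $E$, so it is an equivalence, and (i) follows.

For (ii), the fibre of $\Spec A_D$ over $\fn$ is pro-\'etale over $k$, and we
need its points to be $k$-rational. The Frobenius of $C$ over $k$ is $-p$, so
all finite subgroups of $C$ of order prime to $p$ are defined over $k$. So are
all elements of $\bS$ and all supersingular points of $Y$. This covers the four
cases.
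\end{proof}

\section{Permutation bases and the supersingular fibre}\label{sec:perm}

Let $X$ be a second countable profinite set with a continuous $G$-action. By a
partition of $X$ we mean a $G$-stable partition into finitely many clopen
blocks. Call it \emph{pointed} if each block $U$ contains a point fixed by its
stabilizer $G_U$. In that case $G_U$ is the stabilizer of this point.

Every partition has a pointed refinement. To see this, use induction on the
largest order $n$ of the stabilizer of a point. A subgroup of order greater
than $n$ has no fixed point, so by compactness it stabilizes no block of a
sufficiently fine partition. Take a refinement in which all blocks have
stabilizers of order at most $n$. The blocks which contain a point with
stabilizer of order $n$ have the required property. The induction hypothesis
applies to the union of the others.

Now choose a cofinal sequence $\cP_1,\cP_2,\ldots$ of pointed partitions, each
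refining the one before. The projection $\cP_{i+1}\to\cP_i$ has an equivariant
section $s_i$, because $X\to\cP_i$ has one. Put
\[
\cU_1=\cP_1,\qquad
\cU_{i+1}=\cU_i\cup\bigl(\cP_{i+1}\setminus s_i(\cP_i)\bigr),\qquad
\cU=\bigcup_i\cU_i.
\]
Inductively, $\cU_i\cong\cP_i$ as $G$-sets, and the characteristic functions
$1_U$ for $U\in\cU_i$ form a basis of the functions which are constant on the
blocks of $\cP_i$. For large $i$, the block of $\cP_i$ containing a given point
has the same stabilizer as that point. We have proved the following.

\begin{lem}\label{lem:basis}
There is a countable $G$-stable family $\cU$ of clopen subsets of $X$ whose
characteristic functions form a basis of the locally constant functions on $X$.
Each $G_U$ is the stabilizer of a point. A subgroup which is the stabilizer of
infinitely many points equals $G_U$ for infinitely many $U\in\cU$.
\end{lem}

For $p\leq3$ the profinite set of $R\wedge T$ is $X=\Gamma\backslash\bS$. The
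action of $G$ is induced by conjugation with the elements of $\Gamma$ and with
$\pi$. The stabilizer of $\Gamma g$ in $G_0$ is
$(\Gamma\cap g^{-1}\Gamma g)/\{\pm1\}$. The isogeny points form the subset
$\Gamma\backslash(\cO\cap\bS)$, and this is the disjoint union of the finite
$G$-sets $X_{D_\sigma}$.

\begin{lem}\label{lem:stab}
Let $p\leq3$ and $X=\Gamma\backslash\bS$.
\begin{enumerate}
\item[(a)] If $p=2$, a point fixed by the Klein four-group in $G_0$ is fixed
by $G_0$.
\item[(b)] Each of $1$, $C_p$ and $G_0$ is the stabilizer in $G_0$ of
infinitely many points.
\item[(c)] For every $H\subset G$, the $H$-fixed isogeny points are dense in
$X^H$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Here $\Gamma$ consists of its unique Sylow $2$-subgroup
$Q_8=\{\pm1,\pm\mathbf{i},\pm\mathbf{j},\pm\mathbf{k}\}$ and the elements
$(\pm1\pm\mathbf{i}\pm\mathbf{j}\pm\mathbf{k})/2$. If
$gQ_8g^{-1}\subset\Gamma$, then $g$ normalizes $Q_8$, and therefore it
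normalizes $\Gamma$.

(b) Let $g=1+p^ru$ with $0\neq u\in\cO$. For large $r$ and $\gamma\in\Gamma$,
the element $g\gamma g^{-1}$ lies in $\Gamma$ only if it equals $\gamma$. So
$\Gamma\cap g^{-1}\Gamma g$ is the centralizer of $u$ in $\Gamma$. We obtain
$G_0$ from $u=1$, and $C_p$ from a generator $u$ of the preimage of $C_p$ in
$\Gamma$. We obtain the trivial group from any $u$ outside the finitely many
fields $\Q(\gamma)$.

(c) The point $\Gamma g$ is fixed by $H$ if and only if $g$ satisfies certain
equations $\beta g=\gamma g\beta$, with $\beta\in\Gamma\cup\pi\Gamma$ and
$\gamma\in\Gamma$. These equations are linear and defined over $\Z$. Hence $g$
is a limit of elements of $\cO$ which satisfy the same equations.
\end{proof}

\section{Idempotents in the homotopy fixed point spectral sequence}
\label{sec:idem}

In this section $p\leq3$ and $D$ is admissible. We write $A_D=h(D)$ and use the
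ideal $\fa=(p^c,j^c)\subset\ft$ of Lemma~\ref{lem:trace}. The space
$\Spec(A_D/\fa A_D)$ is $X_D$, so each clopen subset $U\subset X_D$ determines
an idempotent $1_U\in A_D/\fa A_D$.

\begin{lem}\label{lem:idem}
If $U$ is stable under $H\subset G$, then $1_U$ lifts to an element
$a_U\in A_D^H$ which detects a map $B^{hH}\to D$.
\end{lem}
\begin{proof}
The space $\Spec A_D^H$ is the quotient of $\Spec A_D$ by $H$. Hence
$\Spec(A_D^H/\fa A_D^H)=X_D/H$, and $U/H$ defines an idempotent of
$A_D^H/\fa A_D^H$. Let $a\in A_D^H$ be any lift of it. Since
$\fa\subset\ft$, the element $a^2-a$ is a trace for $H$ from $A_D$.

Consider the multiplicative spectral sequence
\[
H^s(H;\pi_t(B\wedge_RD))\Longrightarrow\pi_{t-s}\bigl((B\wedge_RD)^{hH}\bigr).
\]
Traces are infinite cycles, and they annihilate everything in positive
filtration. So if $a$ survives to the $r$-th page, then
\[
(2a-1)\,d_r(a)=d_r(a^2-a)=0.
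\]
Multiplying by $2a-1$ and using $(2a-1)^2=1+4(a^2-a)$, we get $d_r(a)=0$. Thus
$a$ is an infinite cycle, and \eqref{eqn:maps} provides the map.
\end{proof}

Let $\cU$ be a $G$-stable family of clopen subsets of $X_D$ whose
characteristic functions form a basis of the locally constant functions.
Applying Lemma~\ref{lem:idem} to one member of each orbit, we obtain a map
\begin{equation}\label{eqn:phi}
\phi\colon W=\bigvee_{U\in\cU/G}B^{hG_U}\lra D.
\end{equation}
The map $h(\phi)$ is an isomorphism modulo $\fn$. Its source and target are
projective over $B_0$, and $\fn$ is nilpotent in $B_0/\fa B_0$, so it is an
isomorphism modulo $\fa$.

\begin{thm}\label{thm:stable}
There is an equivalence of $R$-modules
$D\vee B^{(\infty)}\simeq W\vee B^{(\infty)}$. For every finite $R$-module $L$,
the map $\phi$ induces an isomorphism
\[
[L,W]/\fm[L,W]\cong[L,D]/\fm[L,D].
\]
\end{thm}
\begin{proof}
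Choose a map $F=B^{(\infty)}\to D$ which is surjective on $h$, and form the
cofibre sequence
\begin{equation}\label{eqn:cofibre}
K\lra W\vee F\lra D\xrightarrow{\;\partial\;}\Sigma K.
\end{equation}
As $B\wedge_RD$ is projective, this splits after base change to $B$. Hence
$B\wedge_RK$ is projective, and the $\Pi$-module $K_0=h(K)$ is projective over
$B_0$. Since $h(\phi)$ is an isomorphism modulo $\fa$, so is the projection
$K_0\to h(F)$. In particular $K_0/\fa K_0$ is free over $\Pi/\fa\Pi$.

We show that $K_0$ is projective over $\Pi$. Let $V=\End_{B_0}(K_0)$. The
functor $\Hom_{B_0}(K_0,-)$ is exact, so $p^c$ acts injectively on $V$, the
element $j^c$ acts injectively on $V/p^cV$, and
$V/\fa V=\End_{B_0}(K_0/\fa K_0)$. The Tate cohomology of any $\Pi$-module is
annihilated by $\ft$. The long exact sequences therefore show that both maps in
\[
\widehat H^0(G;V)\lra\widehat H^0(G;V/p^cV)\lra\widehat H^0(G;V/\fa V)
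\]
are injective. The identity of a free $\Pi/\fa\Pi$-module is a trace, and it
follows that the identity of $K_0$ is a trace. By Higman's criterion $K_0$ is a
summand of $\Pi\otimes_{B_0}K_0$, so it is projective.

Consequently there are $K'\in\Add(B)$ and a map $K'\to K$ which is an
isomorphism on $h$. Both modules become projective over $B$, so this map is an
equivalence and $K\in\Add(B)$. In particular the unit $K\to B\wedge_RK$ is
split injective. Since $B\wedge_R\partial$ is null, so is $\partial$. Thus
$D\vee K\simeq W\vee F$, and \eqref{eqn:swindle} gives the first claim.

For $L'\in\Add(B)$, composition gives a natural isomorphism
$[B,L']\otimes_{[B,B]}[L,B]\cong[L,L']$. Hence $[L,K]\to[L,F]$ is an
isomorphism modulo $\fm$. The second claim follows by applying $[L,-]$ to the
split sequence \eqref{eqn:cofibre} and reducing modulo $\fm$.
\end{proof}

\begin{ex}\label{ex:five}
Let $p=2$ and $D=\TMF_0(5)$. Then $X_D$ is the set of six lines in $C[5]$. An
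element of $\Gamma$ of order $4$ has an eigenvector over $\F_5$, while $Q_8$
acts irreducibly. So $G_0$ acts transitively with stabilizer $C_2$. Taking the
singletons for $\cU$, we find that
\[
\TMF_0(5)\vee B^{(\infty)}\simeq B^{hH}\vee B^{(\infty)}
\]
for a subgroup $H$ with $H\cap G_0=C_2$.
\end{ex}

\section{Additive structure of $\TMF_*\TMF$}\label{sec:additive}

To remove the extra wedge $B^{(\infty)}$ we use the following theorem of
Bass~\cite{Bass}. \emph{Let $\Lambda$ be a right Noetherian ring and $V$ a
countably generated projective right $\Lambda$-module. If $V/V\fb$ is not
finitely generated for any proper two-sided ideal $\fb$, then $V$ is free.}

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $T$ be $\TMF$ or $\tmf$, and let $s\geq1$. There is a
$p$-local equivalence of left $\TMF$-modules
\[
\TMF\wedge T^{\wedge s}\simeq P_p^{(\infty)}.
\]
\end{thm}
\begin{proof}
Let $D=R\wedge T^{\wedge s}$. This is the $s$-th smash power of $R\wedge T$
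over $R$, so it is admissible, with $h(D)=A^{\otimes s}$. Put
\[
P=B\vee B^{hC_p}\vee R\quad\text{if $p\leq3$},\qquad P=B\quad\text{if $p\geq5$}.
\]
By Lemma~\ref{lem:B} and Example~\ref{ex:five} we have
$P^{(\infty)}\simeq P_p^{(\infty)}$.

First we check that $D\in\Add(P)$. If $p\geq5$, then $D$ is a retract of
$B\wedge_RD\in\Add(B)$. If $p\leq3$, form $W$ from the family which
Lemma~\ref{lem:basis} provides for $X_D=(\Gamma\backslash\bS)^s$. By
Lemma~\ref{lem:stab}(a) and the list of subgroups of $A_4$ and $S_3$, each
$G_U\cap G_0$ is $G_0$, or is conjugate to $C_p$, or has order prime to $p$.
Lemma~\ref{lem:B}(b) then gives $W\in\Add(P)$, and Theorem~\ref{thm:stable}
gives $D\in\Add(P)$. Applying Lemma~\ref{lem:stab}(b) to diagonal points, we
see also that $P^{(\infty)}$ is a retract of $W$.

The ring $\Lambda=[P,P]$ is a finite $R_0$-algebra, and $[P,-]$ identifies
$\Add(P)$ with the category of countably generated projective right
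$\Lambda$-modules. So it suffices to verify the hypothesis of Bass for
$V=[P,D]$. We may assume that $\fb$ is maximal. Then $\Lambda/\fb$ is finite
dimensional over $R_0/\fq$ for some maximal ideal $\fq$.

Suppose that $p\leq3$ and $\fq=\fm$. By Theorem~\ref{thm:stable},
$V/\fm V\cong[P,W]/\fm[P,W]$. This has a free $\Lambda/\fm\Lambda$-summand of
infinite rank, so $V/V\fb$ is not finitely generated.

In all other cases $\ft\not\subset\fq$. Let $e\in\Lambda$ be the projection
onto $B$. For $b\in B_0$, multiplication by $\tr(b)$ on $P$ factors through
$B\wedge_RP$, which is a finite wedge of copies of $B$. Hence $e$ generates the
unit ideal of $\Lambda/\fq\Lambda$. The resulting Morita equivalence takes
$V/\fq V$ to the $\Pi/\fq\Pi$-module $h(D)/\fq h(D)$, which maps onto
$A/\fq A$. Let $\kappa$ be an algebraic closure of $R_0/\fq$. It is now enough
to show that $A\otimes_{R_0}\kappa$ maps onto arbitrarily many copies of any
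given simple $\Pi\otimes_{R_0}\kappa$-module.

Fix an $R_0$-algebra map $x\colon B_0\to\kappa$. Such maps are permuted
transitively by $G$, so every simple module contains a vector on which $B_0$
acts through $x$. It is therefore a quotient of $\Pi\otimes_{B_0,x}\kappa$.
This last module is isomorphic to the module of functions on the orbit of any
point $(x,C',\alpha)$ with trivial stabilizer in $G$. There are infinitely many
such points. If $C_x$ is not supersingular, take any $C'$ in the fibre with
$\Aut(C')=\{\pm1\}$. If it is supersingular, take $C'=C_x$ and
$\alpha=1+p^ru$, with $r$ large and $u\in\End(C_x)$ commuting with no
automorphism other than $\pm1$, as in Lemma~\ref{lem:stab}(b). Evaluation at
finitely many distinct points of $\Spec(A\otimes_{R_0}\kappa)$ is surjective,
and this finishes the proof.
\end{proof}

\begin{ex}
At $p=3$ the groups $\pi_*\TMF_0(2)$ are torsion-free, and the torsion of
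$\pi_*\TMF$ is one copy of $\Z/3$ in each degree congruent to
$3,10,13,20,27,30,37$ or $40$ modulo $72$. So $\TMF_t\TMF$ has $3$-torsion
exactly when
\[
t\equiv1,3,4,10,13,20,27,30\pmod{36}.
\]
In these degrees the $3$-primary torsion is an $\F_3$-vector space of countably
infinite dimension.
\end{ex}

\section{Detecting finite summands by isogenies}\label{sec:detect}

We now prove the topological form of Proposition~\ref{prop:proj}. Each $D_S$ is
a product of intermediate rings of Galois extensions of $R$. So it has a
transfer $\tr\colon D_S\to R$, which induces the trace of the \'etale algebra
$A_S$ on $h$ and makes $D_S$ self-dual as an $R$-module.

\begin{thm}\label{thm:detect}
Let $\iota\colon L\to R\wedge T$ be a map from a finite $R$-module. There are a
finite set $S$ of types and an $R$-module map $\rho\colon D_S\to R\wedge T$
such that $\rho\Psi_S\iota=\iota$.
\end{thm}
\begin{proof}
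By Theorem~\ref{thm:main} we may assume that $\iota$ has a retraction $r$. The
composites $\rho\Psi_S\iota$, for all $S$ and all $\rho\colon D_S\to L$, form a
left ideal $J$ of $[L,L]$. We must show that $1\in J$.

By Proposition~\ref{prop:proj} the map $h(\Psi_S\iota)$ is split injective for
some $S$. So the map of projective $B$-modules $B\wedge_R\Psi_S\iota$ has a
retraction $\rho'$. For $b\in B_0$, the composite of $\Psi_S\iota$ with
\[
D_S\lra B\wedge_RD_S\xrightarrow{\;b\rho'\;}B\wedge_RL
\xrightarrow{\;\tr\wedge1\;}L
\]
is multiplication by $\tr(b)$. Hence $\ft\subset J$. This settles the case
$p\geq5$. For $p\leq3$ it leaves us to show that $J+\fm[L,L]=[L,L]$.

Let $\phi\colon W\to R\wedge T$ be the map \eqref{eqn:phi} for the family $\cU$
of Section~\ref{sec:perm}, and let $W_i$ be the finite subwedge indexed by
$\cU_i/G$. By Theorem~\ref{thm:stable} there are $i$ and
$\iota'\colon L\to W_i$ with $\iota\equiv\phi\iota'$ modulo
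$\fm[L,R\wedge T]$. For one block $U$ in each orbit of $\cP_i$, use
Lemma~\ref{lem:stab}(c) to choose an isogeny point $x_U\in U$ fixed by $G_U$.
Let $S$ be the set of their types.

Lemma~\ref{lem:idem}, applied to $\{x_U\}\subset X_{D_S}$, gives maps
$B^{hG_U}\to D_S$. Their duals assemble to a map
\[
\epsilon\colon D_S\lra W'=\bigvee_{U\in\cP_i/G}B^{hG_U},
\]
and modulo $\fn$ the map $h(\epsilon)$ is evaluation on the orbits of the
$x_U$. These orbits meet each block of $\cP_i$ exactly once. So
$\epsilon\Psi_S\phi\colon W_i\to W'$ is an isomorphism on $h$ modulo $\fn$. By
Nakayama's lemma it becomes an equivalence after localizing at $\fm$. As $W_i$
and $W'$ are finite, there are $\tau\colon W'\to W_i$ and
$f\in R_0\setminus\fm$ with $\tau\epsilon\Psi_S\phi=f$ on $W_i$. Then
\[
(r\phi\tau\epsilon)\Psi_S\iota\equiv f\,r\phi\iota'\equiv f\pmod{\fm[L,L]}.
\]
The left hand side lies in $J$, and $f$ is invertible modulo $\fm$.
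\end{proof}

\section{Multiplicative structure and operations}\label{sec:mult}

The maps $\Psi_\sigma$ are multiplicative, so Theorem~\ref{thm:detect} gives
control of the products. We refer to the elements of
$(E_*T)^{\widetilde G}$ as modular forms in two variables; compare
\cite[\S6.2]{BOSS}.

\begin{cor}\label{cor:ring}
For every spectrum $Z$, the map
\[
\TMF_*(T\wedge Z)\lra\prod_{\sigma=(m,N)}\TMF_0(N)_*Z
\]
is injective. A modular form $f$ in two variables comes from $\TMF_*T$ if and
only if, for every type $\sigma=(m,N)$, the modular form $\Psi_\sigma(f)$ of
level $N$ comes from $\pi_*\TMF_0(N)$.
\end{cor}
\begin{proof}
Any class in $\TMF_*(T\wedge Z)$ or in $E_*T$ is supported on a finite
$R$-module mapping to $R\wedge T$. It is therefore fixed by some $\rho\Psi_S$,
and injectivity follows. If $f=\rho\Psi_S(f)$ and $y\in\pi_*D_S$ lifts
$\Psi_S(f)$, then $\rho(y)$ lifts $f$. The converse is clear.
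\end{proof}

For $p=2$, $T=\TMF$ and $Z$ the sphere, the injectivity is due to \cite{BOSS},
where a smaller set of isogenies is shown to suffice.

By a \emph{Hecke operation} of degree $t$ we mean a finite sum of composites
\[
\Sigma^tT\xrightarrow{\;q_\sigma\;}\Sigma^t\TMF_0(N)\xrightarrow{\;y\;}\TMF_0(N)
\xrightarrow{\;\tr\;}\TMF,
\qquad y\in\pi_t\TMF_0(N).
\]

\begin{cor}\label{cor:ops}
There is an equivalence $F(T,\TMF)\simeq\prod_{\mathbb{N}}P_p$. Every phantom
map from $T$ to a $\TMF$-module is null. For every map
$\theta\colon\Sigma^tT\to\TMF$ there is a sequence of Hecke operations which,
on any given finite spectrum mapping to $\Sigma^tT$, eventually agree
with~$\theta$.
\end{cor}
\begin{proof}
We have $F(T,R)=F_R(R\wedge T,R)$. The module $P_p$ is self-dual, in view of
the periods $48$ of $\TMF_0(3)$, $8$ of $\TMF_0(2)$, and $72$ or $24$ of $R$ at
odd primes. So the first claim follows from Theorem~\ref{thm:main}. Each finite
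summand of $R\wedge T$ factors through $R\wedge Z$ for a finite spectrum $Z$
mapping to $T$. Hence the $R$-linear extension of a phantom map vanishes on
every summand $P_p$.

Finally, let $\bar\theta$ be the $R$-linear extension of $\theta$. Choose
$\rho_i\Psi_{S_i}$ to be the identity on the first $i$ summands. By the
self-duality of $D_{S_i}$, the map $\bar\theta\rho_i$ has the form
$\tr(y\cdot-)$. So $\bar\theta\rho_i\Psi_{S_i}$ extends a Hecke operation, and
it agrees with $\bar\theta$ on these summands.
\end{proof}

The usual description of an Adams $\mathrm{E}_2$-term needs flat cooperations.
We obtain these by passing to the associative $R$-algebra
\[
\cE=F_R(P^+,P^+),\qquad P^+=\bigvee_{H\subset G}B^{hH}.
\]
It is Morita equivalent to $R$, because the finite module $P^+$ has $R$ as a
summand.

\begin{thm}\label{thm:flat}
The right $\cE_*$-module $\cE_*\cE$ is projective. For every spectrum $Z$, the
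$\TMF$-based Adams spectral sequence of $Z$ has
\[
\mathrm{E}_2^{s,t}\cong\Ext^{s,t}_{\cE_*\cE}(\cE_*,\cE_*Z),
\]
where $\Ext$ is formed in left comodules over the coring $\cE_*\cE$.
\end{thm}
\begin{proof}
The spectrum $\cE$ is a finite wedge of spectra $B^{hH'}$. So the $R$-module
$\cE\wedge P^+$, with $R$ acting on $P^+$, is a finite wedge of algebras
$B^{hH}\wedge_R(R\wedge B^{hH'})$. These are admissible by
Proposition~\ref{prop:adm}. They lie in $\Add(P^+)$ by Theorem~\ref{thm:stable}
if $p\leq3$, and in $\Add(B)$ if $p\geq5$. Therefore
\[
\cE\wedge\cE\simeq F_R(P^+,\cE\wedge P^+)
\]
is a projective right $\cE$-module. It follows that the $\mathrm{E}_1$-term of
the $\cE$-based Adams spectral sequence is the cobar complex of the comodule
$\cE_*Z$, whose cohomology is the stated $\Ext$. Since $\cE$ is an $R$-module
with $R$ as a retract, the two ring spectra have the same injectives. Their
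Adams spectral sequences thus agree from $\mathrm{E}_2$ onwards.
\end{proof}

\subsection*{Summary}
At each prime we have the following description of the cooperations and
operations of $\TMF$.
\begin{itemize}
\item As left $\TMF_*$-modules, $\TMF_*\TMF$ and $\TMF_*\tmf$ are countable
sums of copies of $\pi_*P_p$, by Theorem~\ref{thm:main}.
\item For $p\leq3$, modulo transfers from $B$, the summands are indexed by a
basis of idempotents on the supersingular fibre, by Theorem~\ref{thm:stable}.
The type of each summand is read off from a stabilizer.
\item Products can be computed in the rings $\pi_*\TMF_0(N)$, by evaluating at
isogenies. The same evaluation decides which modular forms in two variables are
realized in homotopy, by Corollary~\ref{cor:ring}.
\item The Hecke operations are dense among all stable operations, and the
coaction on $\cE_*Z$ determines the $\TMF$-based Adams $\mathrm{E}_2$-term, by
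Corollary~\ref{cor:ops} and Theorem~\ref{thm:flat}.
\end{itemize}
The equivalence of Theorem~\ref{thm:main} depends on choices, and we do not
give closed formul\ae{} for its generators as modular forms.

\end{document}
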